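\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\im}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tS}{{\widetilde\Sigma}}
\newcommand{\E}{\mathbf E}
\newcommand{\D}{\mathcal D}
\newcommand{\sech}{\mathrm{sech}}
\def\<{\langle}
\def\>{\rangle}
\numberwithin{equation}{section}

\begin{document}

\title{The log-log blow-up of the mass critical NLS in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the focusing mass critical nonlinear Schr\"odinger equation (NLS) in any dimension $d\ge2$, we prove that all $H^1$ solutions with negative energy and mass slightly above that of the ground state blow up in finite time, with the ground state as profile and at the exact log-log rate. Merle and Rapha\"el obtained this under a conjectured Spectral Property, and numerical verifications have made their theorem available for $d\le10$. We show that the Spectral Property is false for large $d$. We dispense with it by means of an idea of Cuccagna and Maeda \cite{CM}: the localized terms in the virial identity are bounded by a smoothing estimate for the equation multiplied by a cutoff. No computer assistance is used.
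\end{abstract}

\section{Introduction}

We study the focusing mass critical NLS in $\R^d$, with $d\ge2$,
\begin{equation}\label{nls}
\im\partial_tu+\Delta u=-f(u),\qquad f(u)=|u|^{p-1}u,\qquad p=1+\frac4d .
\end{equation}
Any $u_0\in H^1(\R^d)$ generates a maximal solution $u\in C^0([0,T),H^1)$, and if $T<\infty$ then $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\to T$, see \cite{Caz}. The flow preserves mass, momentum and energy,
\[
\mathbf M(u)=\|u\|_{L^2}^2,\qquad \mathbf P(u)=\mathrm{Im}\int\bar u\nabla u,\qquad \E(u)=\frac12\|\nabla u\|_{L^2}^2-\int\frac{|u|^{p+1}}{p+1}.
\]
The ground state $Q$ is the unique positive radial solution in $H^1$ of
\begin{equation}\label{gs}
-\Delta Q+Q-Q^p=0,
\end{equation}
see Kwong \cite{Kw}. It is smooth, $Q'(r)<0$ for $r>0$, and it decays exponentially. Solutions with $\mathbf M(u_0)<\mathbf M(Q)$ are global, by Weinstein \cite{W1}. Just above this mass, concentration compactness gives the following, see \cite{MR1}.

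\begin{theorem}[Closeness to the ground state]\label{thm:var}
For any $\delta>0$ there is $\alpha>0$ such that, if $u\in H^1\setminus\{0\}$, $\E(u)\le0$ and $\mathbf M(u)\le\mathbf M(Q)+\alpha$, then $\|e^{-\im\gamma}\lambda^{d/2}u(\lambda\,\cdot+X)-Q\|_{H^1}<\delta$ for some $\lambda>0$, $\gamma\in\R$ and $X\in\R^d$. \qed
\end{theorem}

Identifying $\C=\R^2$, the linearization of \eqref{nls} at $e^{\im t}Q$ is
\begin{equation}\label{lin}
\mathcal L=\begin{pmatrix}0&L_-\\-L_+&0\end{pmatrix},\qquad L_+=-\Delta+1-pQ^{p-1},\qquad L_-=-\Delta+1-Q^{p-1}.
\end{equation}
The blow-up theory of Merle and Rapha\"el \cite{MR1,MR2,MR3,MR4} depends on a different object, the quadratic form produced by the virial identity,
\begin{equation}\label{form}
\mathcal H(\eps)=\|\nabla\eps\|_{L^2}^2+\frac2d\int Q^{p-2}\,(y\cdot\nabla Q)\,(p\,\eps_1^2+\eps_2^2)\,dy,\qquad \eps=\eps_1+\im\eps_2 .
\end{equation}
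Set $\Lambda=\frac d2+y\cdot\nabla$. Their \emph{Spectral Property}, conjectured in all dimensions, states that $\mathcal H(\eps)\gtrsim\int(|\nabla\eps|^2+e^{-|y|}|\eps|^2)$ whenever $\eps_1\perp Q,\Lambda Q,y_jQ$ and $\eps_2\perp\Lambda Q,\Lambda^2Q,\partial_jQ$ for all $j$.

Our main result has no spectral hypothesis.

\begin{theorem}\label{thm:main}
For any $d\ge2$ there is $\alpha>0$ with the following property. Let $u_0\in H^1(\R^d)$ satisfy
\begin{equation}\label{data}
\mathbf M(u_0)<\mathbf M(Q)+\alpha\qquad\text{and}\qquad 2\mathbf M(u_0)\E(u_0)<|\mathbf P(u_0)|^2 .
\end{equation}
Then $T<\infty$, and there are $C^1$ functions $\lambda(t)>0$, $\gamma(t)\in\R$ and $X(t)\in\R^d$ such that $X(t)$ converges as $t\to T$ and
\begin{align}
&u(t,x)=\frac{e^{\im\gamma(t)}}{\lambda(t)^{d/2}}\,(Q+w)\Big(t,\frac{x-X(t)}{\lambda(t)}\Big)\quad\text{with}\quad\lim_{t\to T}\|\nabla w(t)\|_{L^2}=0,\label{main1}\\
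&\lim_{t\to T}\lambda(t)\sqrt{\frac{\log|\log(T-t)|}{T-t}}=\sqrt{2\pi}.\label{main2}
\end{align}
\end{theorem}

Theorem \ref{thm:main} cannot be obtained by proving the conjecture.

\begin{theorem}\label{thm:false}
The Spectral Property is false for all sufficiently large $d$.
\end{theorem}

\begin{remark}
The set \eqref{data} is open in $H^1$ and contains $(1+\delta)Q$ for small $\delta>0$. So the log-log regime occurs on an open set of data in every dimension. No symmetry or decay of $u_0$ is assumed.
\end{remark}

\begin{remark}
For $d=1$ the Spectral Property is proved in \cite{MR1}, and the statement of Theorem \ref{thm:main} is due to Merle and Rapha\"el. The numerically assisted verifications by Fibich, Merle and Rapha\"el \cite{FMR} and by Yang, Roudenko and Zhao \cite{YRZ} extend it to $d\le10$, and to $d\le12$ for radial data. As far as we know, Theorem \ref{thm:main} is new for every $d\ge11$, and for $2\le d\le10$ its proof is the first without numerics.
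\end{remark}

\begin{remark}
We do not treat data violating the second inequality in \eqref{data}, for which see \cite{MR3,Ra}. Our constant $\alpha$ is not explicit.
\end{remark}

The log-log law was predicted by Fraiman \cite{Fr} and by Landman et al.\ \cite{LPSS}, and was first proved by Perelman \cite{Pe} for a class of even solutions on the line. The classical virial arguments \cite{Gl,OT} give blow-up for negative energy under assumptions of decay or symmetry, but do not describe it. The description for general $H^1$ data near $Q$ is the achievement of \cite{MR1,MR2,MR3,MR4}. From these papers we take the almost self-similar profiles, most of the orthogonality conditions, the local virial identity, and the idea of following the mass in a ball of exponentially large radius.

The sign of \eqref{form} is a requirement of the method, since it depends on the choice of a virial multiplier. Cuccagna and Maeda \cite{CM} made the same observation about the repulsivity conditions used for the asymptotic stability of solitons on the line, for instance by Martel \cite{Ma}. They keep only a high energy virial inequality, which has localized error terms of arbitrary size. They then multiply the equation by a cutoff, which makes the nonlinearity harmless, and use Kato smoothing to show that the localized terms are, after integration in time, a small fraction of the norm controlled by the virial. See \cite{BCDM,CDM} for later applications to other solitons.

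We transfer this scheme to a blow-up problem. The norm controlled by the virial is now the whole $\dot H^1$ norm. As a result the smoothing estimate follows by compactness, once we know that $\mathcal L$ has no oscillating eigenfunction with finite Dirichlet integral. Embedded eigenvalues were excluded by Collot, Germain and Pacherie \cite{CGP} for $d=1$ and, away from the thresholds, by Kim \cite{Kim} in all dimensions. We also need to exclude internal modes and threshold states. For the cubic equation in $\R^3$, related gap properties were obtained by Costin, Huang and Schlag \cite{CHS}. Our proof is based on bounds for the Pohozaev function of $Q$.

Finally, the radiation profile and the refined virial estimate of \cite{MR4} are not needed here. We bound the outgoing mass flux from below by testing the equation against a solution of the free self-similar equation.

\section{Linearization}\label{sec:lin}

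We use the following classical facts, see \cite{W2,Kw,CGNT}:
\begin{equation}\label{ker}
\ker L_-=\R Q,\qquad \ker L_+=\mathrm{span}\{\partial_jQ\},\qquad L_-\ge0,\qquad L_+\ge0\ \text{ on }Q^\perp .
\end{equation}
Moreover, for a radial and exponentially decaying $\rho$,
\begin{equation}\label{chain}
L_+\Lambda Q=-2Q,\quad L_-(|y|^2Q)=-4\Lambda Q,\quad L_-(y_jQ)=-2\partial_jQ,\quad L_+\rho=|y|^2Q .
\end{equation}
Let $\<u,v\>=\mathrm{Re}\int u\bar v$. Then $\<\Lambda Q,Q\>=0$ and $2\<\rho,Q\>=-\<\Lambda Q,|y|^2Q\>=\|yQ\|_{L^2}^2$. Set
\begin{align*}
\mathcal Z&=\mathrm{span}_\R\{\Lambda Q,\ \partial_jQ,\ \im Q,\ \im|y|^2Q\},\qquad N_g=\mathcal Z\oplus\mathrm{span}_\R\{\rho,\ \im y_jQ\},\\
\mathcal O(w)&=\big(\<w,|y|^2Q\>,\ \<w,y_jQ\>,\ \<w,\im Q\>,\ \<w,\im\Lambda Q\>,\ \<w,Q\>,\ \<w,\im\partial_jQ\>\big),
\end{align*}
where $j=1,\dots,d$. By the above identities and parity, $\mathcal O$ is injective on $N_g$, and its first $d+3$ components are injective on $\mathcal Z$. The operator $\mathcal L$ maps $\mathcal Z$ into itself and is nilpotent there. When we consider eigenvalues or Fourier transforms in time, spaces of $\R^2$ valued functions are complexified.

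\begin{notation} We fix the following conventions.
\begin{enumerate}
\item We write $r=|y|$ and $\<y\>=\sqrt{1+r^2}$. The function $\chi$ is smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We set $\chi_R(y)=\chi(r/R)$.
\item The positive constants $c,C$ and those implicit in $\lesssim$ depend only on $d$. The symbol $o_\alpha(1)$ denotes a quantity which tends to $0$ with $\alpha$, uniformly in time and in the solution.
\item We set
\[
\|w\|_{\tS}=\|\<y\>^{-2}w\|_{L^2},\qquad \|w\|_\Sigma^2=\|\nabla w\|_{L^2}^2+\|w\|_{\tS}^2,
\]
and $\Sigma$ is the completion of $C_c^\infty(\R^d)$ in the latter norm. By Hardy's inequality, with a logarithmic weight if $d=2$, we have $\|\<y\>^{-3/2}w\|_{L^2}\lesssim\|w\|_\Sigma$. Hence the embedding $\Sigma\subset\tS$ is compact. For $d\ge3$ we have $\Sigma=\dot H^1$, which contains no nonzero constant.
\item We write $\E'(v)=-\Delta v-f(v)$, and $Df$ is the real differential of $f$.
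\end{enumerate}
\end{notation}

The next two propositions are proved in Sections \ref{sec:eig} and \ref{sec:low}, respectively.

\begin{proposition}\label{prop:eig}
If $\tau\in\R\setminus\{0\}$, $w\in\Sigma$ and $\mathcal Lw=\im\tau w$, then $w=0$.
\end{proposition}

\begin{proposition}[Smoothing with a cutoff]\label{prop:kato}
For any $\kappa>0$ there are $R,C_\kappa>0$ such that the following holds. Let $I=[s_1,s_2]$, $w\in C^0(I,\Sigma)$, $\mathbf z\in C^0(I,\mathcal Z)$ and $g=\partial_sw-\mathcal Lw-\mathbf z$. Then
\[
\int_I\|w\|_{\tS}^2\le\kappa\int_I\|w\|_\Sigma^2+C_\kappa\int_I\big(\|\chi_Rg\|_{H^{-d}}^2+|\mathcal O(w)|^2\big)+C_\kappa\sum_{j=1,2}\|w(s_j)\|_\Sigma^2 .
\]
\end{proposition}

We will also use a localized form of the coercivity of $L_\pm$.

\begin{lemma}\label{lem:coer}
For all sufficiently large $A$ and all $w\in\Sigma$,
\[
\|\nabla w\|_{L^2}^2+\|w\|_{L^2(r<A)}^2-\<Df(Q)w,w\>\ge c\|w\|_\Sigma^2-C|\mathcal O(w)|^2 .
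\]
\end{lemma}
\begin{proof}
Otherwise there are $A_k\to\infty$ and $\|w_k\|_\Sigma=1$ for which the left side is at most $k^{-1}-k|\mathcal O(w_k)|^2$. A weak limit $w$ belongs to $H^1$ and satisfies $\mathcal O(w)=0$ and $\<L_+\mathrm{Re}\,w,\mathrm{Re}\,w\>+\<L_-\mathrm{Im}\,w,\mathrm{Im}\,w\>\le0$. By \eqref{ker}, $L_+\mathrm{Re}\,w\in\R Q$ and $L_-\mathrm{Im}\,w=0$. Thus $w\in\mathcal Z$, and so $w=0$. Along the subsequence we get $\|w_k\|_{\tS}\to0$ and then $\|\nabla w_k\|_{L^2}\to0$, a contradiction.
\end{proof}

\section{Refined profile, modulation, main estimates and proof of Theorem \ref{thm:main}}\label{sec:mod}

For small $b\ne0$ we set
\[
\mathcal V_b(r)=1-\frac{b^2r^2}4\,\chi\Big(r+3-\frac2{|b|}\Big),\qquad \Theta_b(r)=\int_0^r\sqrt{\mathcal V_b},\qquad \vartheta_b(r)=\int_0^r\Big(1-\frac{b^2\sigma^2}4\Big)_+^{1/2}d\sigma,
\]
and $\mathcal V_0=1$. Then $\mathcal V_b\gtrsim\<y\>^{-1}$ and $\Theta_b(r)\ge\max\{\vartheta_b(r),\pi r/4\}$. Also $\vartheta_b(r)=\pi/(2|b|)$ for $r\ge2/|b|$. Let $X_N$ be the space of continuous functions with finite norm $\|\<y\>^N\cdot\|_{L^\infty}$.

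\begin{proposition}\label{prop:prof}
For small $|b|$ there are positive radial solutions $P_b$ of
\begin{equation}\label{Pb}
-\Delta P_b+\mathcal V_bP_b=P_b^p,\qquad P_0=Q,
\end{equation}
such that $P_b$ and $\nabla P_b$ are $C^1$ functions of $b^2\ge0$ with values in every $X_N$. For every $\eta\in(0,1)$,
\begin{equation}\label{Pdec}
|\nabla^jP_b|\lesssim P_b\quad(j\le3),\qquad P_b\le C_\eta e^{-(1-\eta)\Theta_b}.
\end{equation}
With $d_0=\frac14\|yQ\|_{L^2}^2$ we have, as $b\to0$,
\begin{equation}\label{Mb}
M(b):=\mathbf M(P_b)-\mathbf M(Q)=(d_0+o(1))b^2,\qquad M'(b)=O(|b|).
\end{equation}
\end{proposition}
\begin{proof}
Let $\mathcal R_b=(-\Delta+\mathcal V_b)^{-1}$. For $N\ge0$ and large $K=K(N)$, the function $h=(K^2+r^2)^{-N/2}$ satisfies $|\Delta h|\le\frac12\mathcal V_bh$. By the maximum principle, $\mathcal R_b:X_{N+1}\to X_N$ is bounded uniformly in $b$. The map $b^2\mapsto\mathcal V_b\in X_{-4}$ is $C^1$, with derivative $-r^2/4$ at $0$. By the resolvent identity, $b^2\mapsto\mathcal R_b$ is $C^1$ with values in the bounded operators from $X_{N+12}$ to $X_N$.

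The map $P\mapsto|P|^p$ is $C^1$ from $X_N$ to $X_{pN}$. Take $(p-1)N>12$ and consider $P=\mathcal R_b|P|^p$ in the radial part of $X_N$. At $(b,P)=(0,Q)$ its linearization is a compact perturbation of the identity, which is injective by \eqref{ker}. The implicit function theorem gives $P_b$, which is positive by the equation. Iterating the equation, we get the $C^1$ dependence in every $X_N$. By \eqref{Pb} the same holds for $\Delta P_b$, hence for $\nabla P_b$. Since $\partial_{b^2}P_b|_{b=0}=\rho/4$, we obtain \eqref{Mb}.

The first bound in \eqref{Pdec} follows from Harnack's inequality and interior elliptic estimates. For the second we use Agmon's method. Multiplying \eqref{Pb} by $e^{2\varphi}P_b$ with $\varphi=\min\{(1-\eta)\Theta_b,k\}$, we get
\[
\int(\eta\mathcal V_b-P_b^{p-1})e^{2\varphi}P_b^2\le0 .
\]
Outside a ball depending only on $\eta$ we have $2P_b^{p-1}\le\eta\mathcal V_b$. Letting $k\to\infty$ gives $\int\<y\>^{-1}e^{2(1-\eta)\Theta_b}P_b^2\le C_\eta$. Harnack's inequality turns this into a pointwise bound, and the power of $\<y\>$ is absorbed by increasing $\eta$.
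\end{proof}

Our profile is $Q_b=e^{-\im br^2/4}P_b$. It satisfies $|\Lambda Q_b|\lesssim\<y\>^2P_b$ and
\begin{equation}\label{Qb}
\E'(Q_b)+Q_b-\im b\Lambda Q_b=-\Psi_b,\qquad\Psi_b=\Big(\mathcal V_b-1+\frac{b^2r^2}4\Big)Q_b .
\end{equation}
The error $\Psi_b$ is supported in $r\ge2/|b|-2$. By scaling,
\begin{equation}\label{EQb}
2\E(Q_b)=\<\E'(Q_b),\Lambda Q_b\>=-\<\Psi_b,\Lambda Q_b\>.
\end{equation}
Hence, by \eqref{Pdec}, for suitable constants $C_\eta\ge1$,
\begin{equation}\label{Gamma}
\|\<y\>^4\Psi_b\|_{H^1}^2+|\E(Q_b)|\le\Gamma(b):=\inf_{0<\eta<1}C_\eta e^{-(1-\eta)\pi/|b|}.
\end{equation}
We set $\Gamma(0)=0$. The function $\Gamma$ increases with $|b|$, and $\log\Gamma$ is Lipschitz in $1/|b|$. Also $|b|\log\Gamma(b)\to-\pi$ as $b\to0$.

Let $u$ be as in Theorem \ref{thm:main}. After a Galilean transformation we can assume that
\[
\mathbf P(u_0)=0,\qquad E_0:=\E(u_0)<0 .
\]
Theorem \ref{thm:var}, the implicit function theorem and the injectivity on $\mathcal Z$ of the first $d+3$ components of $\mathcal O$ give the usual decomposition, see \cite{MR2}.

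\begin{lemma}[Modulation]
If $\alpha$ is small, there are $C^1$ functions $\lambda,\gamma,X,b$ on $[0,T)$ such that
\[
v(t,y):=e^{-\im\gamma}\lambda^{d/2}u(t,\lambda y+X)=Q_b+\eps,\qquad |b|+\|\eps\|_{H^1}=o_\alpha(1),
\]
\begin{equation}\label{orth}
\<\eps,|y|^2Q_b\>=\<\eps,y_jQ_b\>=\<\eps,\im Q_b\>=\<\eps,\im\Lambda Q_b\>=0 .
\end{equation}
\qed
\end{lemma}

We use the time $s=\int_0^t\lambda^{-2}dt'$ and set
\[
\ell=-\frac{\lambda_s}\lambda,\qquad \mathrm{Mod}=|b_s|+|\gamma_s-1|+|\ell-b|+\frac{|X_s|}\lambda,\qquad \D=\|\eps\|_\Sigma^2+\lambda^2|E_0| .
\]
Since $\lambda^2E_0=\E(v)$ and $\E(Q)=0$, we have $\D=o_\alpha(1)$. In particular $\lambda$ is bounded above. Equation \eqref{nls} becomes
\begin{align}
v_s&=-\im\E'(v)-\im\gamma_sv-\ell\Lambda v+\frac{X_s}\lambda\cdot\nabla v\label{eqv}\\
&=-\im(H_b\eps-\Psi_b-N)-\im(\gamma_s-1)v-(\ell-b)\Lambda v+\frac{X_s}\lambda\cdot\nabla v,\label{eqe}
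\end{align}
where $H_b=-\Delta+1-\im b\Lambda-Df(Q_b)$ is symmetric and $N=f(v)-f(Q_b)-Df(Q_b)\eps$.

The following three estimates are proved in Sections \ref{sec:par}--\ref{sec:low}.

\begin{proposition}\label{prop:mod}
We have
\begin{align}
\mathrm{Mod}&\lesssim\|\eps\|_\Sigma+\Gamma(b)^{1/2},\label{mod1}\\
|\ell-b|&\lesssim|b_s|+\|\eps\|_\Sigma^2+\Gamma(b),\label{mod2}\\
|\mathcal O(\eps)|^2&\le o_\alpha(1)\D+\Gamma(b).\label{mod3}
\end{align}
\end{proposition}

\begin{proposition}[Virial inequality]\label{prop:vir}
We have
\[
b_s\ge c\D-C\|\eps\|_{\tS}^2-C\Gamma(b)\qquad\text{and}\qquad |b_s|\lesssim\D+\Gamma(b).
\]
\end{proposition}

\begin{proposition}[Smoothing inequality]\label{prop:smooth}
Let $\kappa>0$. If $\alpha$ is small enough, then for any $s_1\le s_2$
\[
\int_{s_1}^{s_2}\|\eps\|_{\tS}^2\le2\kappa\int_{s_1}^{s_2}\D+C_\kappa\int_{s_1}^{s_2}\Gamma(b)+C_\kappa\sum_{j=1,2}\|\eps(s_j)\|_\Sigma^2 .
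\]
\end{proposition}

The variable $s$ ranges over all of $[0,\infty)$. Indeed $|\ell|\le1$ by \eqref{mod1}, so on a bounded range $\lambda$ would stay bounded above and below, giving $T<\infty$ with bounded $H^1$ norm.

The next lemma replaces the pointwise virial estimate of Merle and Rapha\"el. Its proof is the construction of a storage function, as in Willems \cite{Wi}.

\begin{lemma}\label{lem:beta}
There is a continuous function $\beta$ on $[0,\infty)$ such that
\begin{align}
&|\beta-b|\lesssim\|\eps\|_\Sigma^2,\qquad \Gamma(b)\le o_\alpha(1)\D+C\Gamma(\beta),\label{beta1}\\
&\beta(s_2)-\beta(s_1)\ge\int_{s_1}^{s_2}\big(c\D-C\Gamma(\beta)\big)\qquad\text{for all }s_1\le s_2,\label{beta2}\\
&|\ell-\beta|+|b_s|+\mathrm{Mod}^2\lesssim\D+\Gamma(\beta).\label{beta3}
\end{align}
\end{lemma}
\begin{proof}
Integrate Proposition \ref{prop:vir} and use Proposition \ref{prop:smooth} with a small $\kappa=\kappa(d)$. For some $c_1,C_1>0$ and $h=c_1\D-C_1\Gamma(b)$ we get
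\[
b(s_1)-C_1\|\eps(s_1)\|_\Sigma^2+\int_{s_1}^{s}h\le b(s)+C_1\|\eps(s)\|_\Sigma^2\qquad\text{for }0\le s_1\le s .
\]
Let $\beta(s)$ be the maximum of the left side over $s_1\in[0,s]$. Then $\beta$ is continuous, $|\beta-b|\le C_1\|\eps\|_\Sigma^2$, and $\beta(s)-\int_0^sh$ is nondecreasing.

If $\|\eps\|_\Sigma\ge|b|$, then $\Gamma(b)\le o_\alpha(1)b^2\le o_\alpha(1)\D$. Otherwise $|\beta-b|\le C_1b^2$, so $1/|\beta|-1/|b|$ is bounded and $\Gamma(b)\lesssim\Gamma(\beta)$. This proves \eqref{beta1}, and \eqref{beta2} follows. Propositions \ref{prop:mod} and \ref{prop:vir} give \eqref{beta3}.
\end{proof}

Inequality \eqref{beta2} limits how fast $\beta$ can decrease. The opposite bound comes from the radiation of mass and is proved in Section \ref{sec:flux}. We call a time $s$ \emph{good} if $\beta(s)>0$ and $\D(s)\le e^{-\pi/(2\beta(s))}$.

\begin{proposition}[Loss of mass]\label{prop:flux}
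There is $\eta_0=\eta_0(d)>0$, and for every $\eta\in(0,\eta_0]$ there is $B_\eta>0$ depending only on $d$ and $\eta$, such that the following holds. If $s_1$ is good and $B:=\beta(s_1)\le B_\eta$, there is a good time $s_2$ with
\[
0<s_2-s_1\le e^{(1+9\eta)\pi/B},\qquad\beta(s_2)=(1-\eta)B,
\]
and on $[s_1,s_2]$ we have $\beta\le(1+\eta)B$ and $\D\le B^{3/2}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\alpha$ so small that $|\beta|\le B_{\eta_0}$ at all times. By \eqref{beta2} and \eqref{beta3},
\begin{equation}\label{lam}
\Big|\log\frac{\lambda(s_2)}{\lambda(s_1)}+\int_{s_1}^{s_2}\beta\Big|\lesssim|\beta(s_1)|+|\beta(s_2)|+\int_{s_1}^{s_2}\Gamma(\beta).
\end{equation}

Suppose that $\beta\le0$ on $[0,\infty)$. Then \eqref{lam} gives $\log\lambda(s)\ge\log\lambda(0)-1+\frac12\int_0^s|\beta|$. So $\lambda$ is bounded below. Since it is also bounded above, $\int_0^\infty|\beta|<\infty$. By \eqref{beta2}, $\int_0^\infty\D<\infty$, which contradicts $\D\ge\lambda^2|E_0|$. Thus $\beta(s_*)>0$ for some $s_*$.

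By \eqref{beta2}, $\beta$ has locally bounded variation and $d\beta\ge-C\Gamma(\beta)\,ds$. As long as $\beta>0$, the chain rule gives $d\,e^{(1-\eta)\pi/\beta}\le C_\eta\,ds$ for every $\eta\in(0,1)$. Therefore $\beta>0$ on $[s_*,\infty)$ and
\begin{equation}\label{liminf}
\liminf_{s\to\infty}\beta(s)\log s\ge\pi .
\end{equation}

There is a good time $s_0\ge s_*$. Otherwise \eqref{beta2} would give $d\beta\ge ce^{-\pi/(2\beta)}ds$ on $[s_*,\infty)$, and $\beta$ would be unbounded. Let $\eta=\eta_0$. Iterating Proposition \ref{prop:flux}, we obtain good times $s_k$ with
\[
\beta(s_k)=B_k:=(1-\eta)^k\beta(s_0),\qquad s_{k+1}\le s_0+(k+1)e^{(1+9\eta)\pi/B_k}.
\]
Since $\beta$ is continuous and positive, $s_k\to\infty$. The bounds on $[s_k,s_{k+1}]$ show that $\beta\to0$, $\D\to0$ and
\[
\limsup_{s\to\infty}\beta(s)\log s\le(1+\eta)(1+9\eta)\pi .
\]
We now have good times at which $\beta$ is arbitrarily small, so the same argument applies with any $\eta\le\eta_0$. With \eqref{liminf} we conclude that $\beta(s)\log s\to\pi$.

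By \eqref{lam}, uniformly in $s'\ge s$ as $s\to\infty$,
\[
\log\frac{\lambda(s')}{\lambda(s)}=o(1)-(\pi+o(1))\int_s^{s'}\frac{d\sigma}{\log\sigma}.
\]
Consequently $T<\infty$ and
\[
T-t=\int_s^\infty\lambda^2=(1+o(1))\frac{\lambda^2(s)\log s}{2\pi},\qquad\log|\log(T-t)|=(1+o(1))\log s .
\]
This is \eqref{main2}. Since $b\to0$ and $\D\to0$, \eqref{main1} holds with $w=Q_b-Q+\eps$. The center $X$ converges because $|X_s|\lesssim\lambda$. Undoing the Galilean transformation adds a linear function of $t$ to $X$, changes $\gamma$, and multiplies $v$ by $e^{\im\lambda k\cdot y}$ for a fixed $k\in\R^d$. Since $\lambda\to0$, the conclusions are preserved.
\end{proof}

\section{Proof of Proposition \ref{prop:mod}}\label{sec:par}

We have $|N|\lesssim P_b^{p-2}|\eps|^2$ where $2|\eps|\le P_b$, and $|N|\lesssim|\eps|^p$ elsewhere. Thus $|N|\lesssim\min\{P_b^{p-2}|\eps|^2,|\eps|^p\}$ if $p\le2$, and $|N|\lesssim|\eps|^2+|\eps|^p$ if $p>2$. By the Sobolev inequality for $\<y\>^{-2}\eps$, in both cases
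\begin{equation}\label{N}
\int\<y\>^2P_b|N|\le C\|\eps\|_{\tS}^2+o_\alpha(1)\|\eps\|_\Sigma^2,\qquad\|\chi_RN\|_{L^1}\le C_R\,o_\alpha(1)\|\eps\|_\Sigma .
\end{equation}
For any $\delta>0$, the remainder in the second order Taylor expansion of $|Q_b+\eps|^{p+1}$ is bounded by $\delta P_b^{p-1}|\eps|^2+C_\delta|\eps|^{p+1}$. Also $\int|\eps|^{p+1}\lesssim\|\eps\|_{L^2}^{4/d}\|\nabla\eps\|_{L^2}^2$. Hence
\begin{equation}\label{en}
\lambda^2E_0=\E(Q_b)+\<\E'(Q_b),\eps\>+\frac12\|\nabla\eps\|_{L^2}^2-\frac12\<Df(Q)\eps,\eps\>+o_\alpha(1)\|\eps\|_\Sigma^2 .
\end{equation}

Differentiate \eqref{orth}, using \eqref{eqe} and $v_s=b_s\partial_bQ_b+\eps_s$. This gives a linear system for $(b_s,\gamma_s-1,\ell-b,X_s/\lambda)$. Since $\partial_bQ_b|_{b=0}=-\im r^2Q/4$, its matrix is $o_\alpha(1)$-close to the invertible matrix of the first $d+3$ components of $\mathcal O$ in a basis of $\mathcal Z$. Its right side is $O(\|\eps\|_\Sigma+\Gamma(b)^{1/2})$, by the symmetry of $H_b$, \eqref{Pdec}, \eqref{Gamma} and \eqref{N}. This proves \eqref{mod1}.

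Next, by \eqref{orth},
\[
\tfrac12\partial_s\|yQ_b\|_{L^2}^2=\<r^2Q_b,v_s\>+b_s\<r^2\partial_bQ_b,\eps\>.
\]
From \eqref{Qb} we compute $H_b(\im r^2Q_b)=-\im r^2\Psi_b-4\im\Lambda Q_b+2br^2Q_b$. The last two terms are orthogonal to $\eps$. Moreover $r^2Q_b$ is orthogonal to $\im\Psi_b$, $\im Q_b$ and $\partial_jQ_b$. So \eqref{eqe} yields
\[
\tfrac12\partial_s\|yQ_b\|_{L^2}^2=(\ell-b)\|yQ_b\|_{L^2}^2-\<\im r^2\Psi_b,\eps\>-\<\im r^2Q_b,N\>+O(\mathrm{Mod}\,\|\eps\|_{\tS}),
\]
which implies \eqref{mod2}.

By \eqref{orth}, the first $d+3$ components of $\mathcal O(\eps)$ are $o_\alpha(1)\|\eps\|_\Sigma$. By \eqref{Qb} and \eqref{en}, $|\<\eps,Q\>|\le o_\alpha(1)\|\eps\|_\Sigma+\lambda^2|E_0|+\Gamma(b)$. Finally,
\[
0=\mathbf P(v)=-2\<\im\nabla Q_b,\eps\>+O(\|\eps\|_{L^2}\|\nabla\eps\|_{L^2})
\]
gives $|\<\eps,\im\nabla Q\>|\le o_\alpha(1)\|\eps\|_\Sigma$. Squaring these bounds, we obtain \eqref{mod3}. \qed

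\section{High energies: proof of Proposition \ref{prop:vir}}

This is the local virial computation of \cite{MR1,MR2}, except that we only need the size of the localized terms. Let
\[
\mathcal I(b)=\tfrac12\<\im\Lambda Q_b,Q_b\>=\tfrac b4\|yP_b\|_{L^2}^2,\qquad\text{so that}\quad\mathcal I'(b)=d_0+o_\alpha(1).
\]
By \eqref{orth}, $\partial_s\mathcal I(b)=\<\im\Lambda Q_b,v_s\>+b_s\<\im\Lambda\partial_bQ_b,\eps\>$. The function $\im\Lambda Q_b$ is orthogonal to $\im Q_b$, $\Lambda Q_b$ and $\partial_jQ_b$. So \eqref{eqe} gives
\[
\partial_s\mathcal I(b)=\<\Psi_b,\Lambda Q_b\>-\<H_b\Lambda Q_b,\eps\>+\<N,\Lambda Q_b\>+O(\mathrm{Mod}\,\|\eps\|_{\tS}).
\]
By scaling, $(-\Delta-Df(Q_b))\Lambda Q_b=(\Lambda+2)\E'(Q_b)$. Hence \eqref{Qb} gives $H_b\Lambda Q_b=2\E'(Q_b)-\Lambda\Psi_b$. By \eqref{EQb}, the first two terms on the right add up to
\[
-2\E(Q_b)-2\<\E'(Q_b),\eps\>+\<\Lambda\Psi_b,\eps\>.
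\]
Using \eqref{en}, \eqref{N}, \eqref{Gamma} and \eqref{mod1}, we get
\[
\mathcal I'(b)b_s=\|\nabla\eps\|_{L^2}^2+2\lambda^2|E_0|+O\big((\|\eps\|_\Sigma+\Gamma(b)^{1/2})\|\eps\|_{\tS}\big)+o_\alpha(1)\|\eps\|_\Sigma^2 .
\]
Both inequalities of Proposition \ref{prop:vir} follow. \qed

\section{Low energies: proof of Propositions \ref{prop:kato} and \ref{prop:smooth}}\label{sec:low}

\begin{lemma}\label{lem:res}
For any $\kappa>0$ there are $R,C_\kappa>0$ such that, for all $\tau\in\R$, $w\in\Sigma$ and $\mathbf z\in\mathcal Z$,
\[
\|w\|_{\tS}^2\le\kappa\|w\|_\Sigma^2+C_\kappa\|\chi_R((\im\tau-\mathcal L)w-\mathbf z)\|_{H^{-d}}^2+C_\kappa|\mathcal O(w)|^2 .
\]
\end{lemma}
\begin{proof}
Suppose that for each $k$ the inequality with $R=C_\kappa=k$ fails for some $(\tau_k,w_k,\mathbf z_k)$ with $\|w_k\|_{\tS}=1$. Then $w_k$ is bounded in $\Sigma$. Along a subsequence it converges weakly to a $w\in\Sigma$ with $\|w\|_{\tS}=1$ and $\mathcal O(w)=0$, and
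\[
(\im\tau_k-\mathcal L)w_k-\mathbf z_k\to0\quad\text{in the sense of distributions}.
\]
It is enough to show that $w\in N_g$, since then $\mathcal O(w)=0$ forces $w=0$.

If $|\tau_k|\to\infty$, we divide by $\tau_k$ and find $w\in\mathcal Z$, because $\mathcal Z$ is finite dimensional. Otherwise we can assume $\tau_k\to\tau$, and then $(\im\tau-\mathcal L)w\in\mathcal Z$. If $\tau\ne0$, the operator $\im\tau-\mathcal L$ is invertible on $\mathcal Z$, so $w\in\mathcal Z$ by Proposition \ref{prop:eig}. If $\tau=0$, by \eqref{chain} there is $w'\in N_g$ with $\mathcal L(w-w')=0$. Then $(1-\Delta)(w-w')\in L^2$, so $w-w'\in H^2$, and \eqref{ker} gives $w\in N_g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kato}]
Extend $\mathbf z$ by $0$. Extend $w$ by $e^{s-s_1}w(s_1)$ for $s<s_1$ and by $e^{s_2-s}w(s_2)$ for $s>s_2$. The extension of $w$ is continuous, so $g$ acquires no singular part at $s_1$ or $s_2$. Moreover
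\[
\int_{\R\setminus I}\big(\|w\|_\Sigma^2+\|\chi_Rg\|_{H^{-d}}^2+|\mathcal O(w)|^2\big)\le C_R\sum_{j=1,2}\|w(s_j)\|_\Sigma^2 .
\]
Now apply Lemma \ref{lem:res} to the Fourier transforms in $s$ of $w$ and $\mathbf z$, integrate in $\tau$, and use Plancherel's theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
We have $\mathcal L=-\im H_0$. We apply Proposition \ref{prop:kato} with $w=\eps$ and
\[
\mathbf z=\frac\im4b_sr^2Q-\im(\gamma_s-1)Q-(\ell-b)\Lambda Q+\frac{X_s}\lambda\cdot\nabla Q .
\]
By \eqref{eqe}, $g$ is the sum of $-\im(H_b-H_0)\eps+\im\Psi_b+\im N$ and of terms whose $L^2(r<2R)$ norm is at most $C_R\,o_\alpha(1)\mathrm{Mod}$. By \eqref{N}, \eqref{mod1} and the embedding $L^1\subset H^{-d}$,
\[
\|\chi_Rg\|_{H^{-d}}^2\le C_R\big(o_\alpha(1)\D+\Gamma(b)\big).
\]
We conclude by \eqref{mod3}, since $R$ and $C_\kappa$ do not depend on $\alpha$.
\end{proof}

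\section{The loss of mass: proof of Proposition \ref{prop:flux}}\label{sec:flux}

For large $A$ let $\zeta_A=\min\{1,(2-r/A)_+\}$, and set
\[
m_A=\int\zeta_A|v|^2-\mathbf M(Q),\qquad \Phi_A=\int_{A<r<2A}|v|^2 .
\]

\begin{lemma}
We have
\begin{equation}\label{mass1}
c\D-C(\Gamma(\beta)+A^{-1})\le m_A-M(\beta)\le C(A^4\D+\Gamma(\beta)+A^{-1}).
\end{equation}
Whenever $\ell\ge0$, we also have
\begin{equation}\label{mass2}
\partial_sm_A\le-(\ell-A^{-1})\Phi_A+2A^{-1}\Phi_A^{1/2}\|\nabla v\|_{L^2(r>A)} .
\end{equation}
\end{lemma}
\begin{proof}
We have $m_A=M(b)+2\<Q_b,\eps\>+\int\zeta_A|\eps|^2+O(A^{-1})$. By \eqref{Qb} and \eqref{orth}, $\<Q_b+\E'(Q_b),\eps\>=-\<\Psi_b,\eps\>$. So \eqref{en} gives
\begin{align*}
m_A={}&M(b)+2\lambda^2|E_0|+\|\nabla\eps\|_{L^2}^2+\int\zeta_A|\eps|^2-\<Df(Q)\eps,\eps\>\\
&+2\E(Q_b)-2\<\Psi_b,\eps\>+o_\alpha(1)\D+O(A^{-1}).
\end{align*}
By \eqref{Mb} and \eqref{beta1}, $M(b)=M(\beta)+o_\alpha(1)\D$. Now \eqref{mass1} follows from Lemma \ref{lem:coer}, \eqref{Gamma}, \eqref{mod3} and \eqref{beta1}. Inequality \eqref{mass2} follows from $|X_s|\le\lambda$ and the local conservation of mass for \eqref{eqv},
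\[
\partial_sm_A=2\,\mathrm{Im}\int\bar v\,\nabla\zeta_A\cdot\nabla v+\int\Big(\ell y-\frac{X_s}\lambda\Big)\cdot\nabla\zeta_A\,|v|^2 .\qedhere
\]
\end{proof}

For small $b>0$, let $\widetilde Z_b$ be the smooth radial solution of $\Delta\widetilde Z_b=(1-b^2r^2/4)\widetilde Z_b$ with $\widetilde Z_b(0)=1$. It satisfies $\widetilde Z_b\ge1$ for $r\le2/b$. The function $Z_b=e^{-\im br^2/4}\widetilde Z_b$ solves $(\Delta-1+\im b\Lambda)Z_b=0$.

\begin{lemma}\label{lem:Z}
We have $|Z_b|+\<y\>^{-1}|\nabla Z_b|\lesssim b^{-d}\<y\>^{-(d-1)/2}e^{\vartheta_b(r)}$.
\end{lemma}
\begin{proof}
On $[0,r_1]$, with $r_1=2/b+1$, let $k^2=\max\{1-b^2r^2/4,2b\}$. Then $k$ is nonincreasing, $|1-b^2r^2/4|\le k^2$ and $\int_0^rk\le\vartheta_b(r)+C$. The function $J=(\widetilde Z_b')^2+k^2\widetilde Z_b^2$ satisfies $J'\le2kJ$. Hence $|\widetilde Z_b|+|\widetilde Z_b'|\lesssim b^{-1/2}e^{\vartheta_b}$ on $[0,r_1]$.

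For $r\ge r_1$, the function $h=r^{(d-1)/2}\widetilde Z_b$ solves $h''+\omega h=0$, where
\[
\omega=\frac{b^2r^2}4-1-\frac{(d-1)(d-3)}{4r^2}
\]
is increasing and $b/2\le\omega\le r^2$. So $h^2+(h')^2/\omega$ is nonincreasing. At $r_1$ it is $O(b^{-d-1}e^{\pi/b})$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flux}]
Let $q=\min\{p-1,1\}$ and
\[
G=e^{-\pi/B},\qquad A=G^{-6\eta},\qquad S=G^{-1-9\eta}.
\]
Here $\eta<1/50$ is fixed and $B$ is small in terms of $\eta$. The symbol $o_B(1)$ refers to $B\to0$. The letter $K$ denotes constants depending only on $d$.

Let $[s_1,s_2]$ be the largest subinterval of $[s_1,s_1+S]$ starting at $s_1$ on which $|\beta-B|\le\eta B$ and $\D\le B^{3/2}$. On it, $\Gamma(\beta)\le G^{1-\eta}$ and, by \eqref{beta3}, $\ell\ge B/2$. By \eqref{beta2},
\begin{equation}\label{intD}
\int_{s_1}^{s_2}\D\lesssim B+SG^{1-\eta}\lesssim SG^{1-\eta}=G^{-10\eta}.
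\end{equation}
From \eqref{mass2} and the exponential decay of $Q_b$ we get
\[
\partial_sm_A\le-\tfrac B4\Phi_A+CB^{-1}A^{-2}(\D+G).
\]
The integral of the last term over $[s_1,s_2]$ is $O(B^{-1}G^{2\eta})$. Since $s_1$ is good, \eqref{mass1} gives $m_A(s_1)\le(d_0+o_B(1))B^2$. Using \eqref{mass1} again, for $s\in[s_1,s_2]$ we obtain
\begin{equation}\label{boot}
d_0\beta(s)^2+c\D(s)+\frac B4\int_{s_1}^s\Phi_A\le(d_0+o_B(1))B^2 .
\end{equation}
In particular $\beta(s_2)<(1+\eta)B$ and $\D(s_2)<B^{3/2}$. So either $\beta(s_2)=(1-\eta)B$ or $s_2=s_1+S$.

In the first case $\beta\ge\beta(s_2)$ on $[s_1,s_2]$. Applying \eqref{beta2} on $[s_2-\delta,s_2]$ and letting $\delta\to0$, we find $\D(s_2)\lesssim\Gamma(\beta(s_2))$. So $s_2$ is good, as required.

It remains to exclude $s_2=s_1+S$. In that case we divide $[s_1,s_2]$ into intervals of equal length comparable to $G^{-1/4}$. By \eqref{intD}, \eqref{boot} and Chebyshev's inequality, one of them, say $I$, satisfies
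\begin{equation}\label{window}
\frac1{|I|}\int_I\D\lesssim G^{1-\eta},\qquad\frac1{|I|}\int_I\Phi_A\lesssim S^{-1}.
\end{equation}
Let $b_0$ be a value taken by $b$ on $I$. By \eqref{beta1} and \eqref{beta3},
\[
|b_0-B|\le(\eta+o_B(1))B,\qquad |b-b_0|\le G^{1/2}\quad\text{on }I .
\]
Hence $G^{-1/2+\eta}\le e^{\pi/(2b_0)}\le b_0^{d}G^{-1/2-\eta}$, and $|\vartheta_b-\vartheta_{b_0}|\le1$ on $I$.

Set $\psi=\chi_AZ_{b_0}$. From \eqref{eqv},
\begin{equation}\label{test}
\begin{aligned}
\<f(Q_b),\psi\>={}&-\<v,(\Delta-1+\im b_0\Lambda)\psi\>-\<f(v)-f(Q_b),\psi\>+\partial_s\<v,\im\psi\>\\
&+\Big[(\gamma_s-1)\<v,\psi\>-(\ell-b_0)\<v,\im\Lambda\psi\>+\frac{X_s}\lambda\cdot\<v,\im\nabla\psi\>\Big].
\end{aligned}
\end{equation}
Call the four terms on the right $T_1,\dots,T_4$. Let $\psi^*=|\psi|+|\nabla\psi|+|\Lambda\psi|$. By \eqref{Pdec} and Lemma \ref{lem:Z},
\begin{equation}\label{psi}
P_b^a\psi^*\le G^{-K\eta}e^{(1-a)\vartheta_{b_0}}\,1_{\{r\le2A\}}\qquad\text{for }0\le a\le p .
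\end{equation}

The left side of \eqref{test} equals $\int\chi_AP_b^p\widetilde Z_{b_0}\cos((b-b_0)r^2/4)$. For $r\le2/b_0$ the integrand is at least $P_b^p/2$. By \eqref{psi}, the region $r>2/b_0$ contributes $O(G^{q/2-K\eta})$. Thus
\begin{equation}\label{lower}
\<f(Q_b),\psi\>\ge c-G^{q/2-K\eta}\qquad\text{on }I .
\end{equation}

We average \eqref{test} against a function $\theta\in C_c^1(I)$ with $\int\theta=1$, $0\le\theta\lesssim|I|^{-1}$ and $|\theta'|\lesssim|I|^{-2}$. The function
\[
(\Delta-1+\im b_0\Lambda)\psi=2\nabla\chi_A\cdot\nabla Z_{b_0}+(\Delta\chi_A+\im b_0\,y\cdot\nabla\chi_A)Z_{b_0}
\]
is supported in $A\le r\le2A$. By Lemma \ref{lem:Z}, its $L^2$ norm is $O(A^{1/2}G^{-1/2-\eta})$. So \eqref{window} gives
\[
\int\theta|T_1|\lesssim S^{-1/2}A^{1/2}G^{-1/2-\eta}=G^{\eta/2}.
\]
Next, $|f(v)-f(Q_b)|\lesssim P_b^q|\eps|+|\eps|^p$, and $\|\eps\|_{L^a(r<2A)}\le G^{-K\eta}\D^{1/2}$ for $1\le a\le p$. By \eqref{psi},
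\begin{align*}
|T_2|&\le G^{-K\eta}\big(G^{-(1-q)/2}\D^{1/2}+G^{-1/2}\D^{(1+q)/2}\big),\\
\int|v|\psi^*\,dy&\le G^{-K\eta}\big(1+G^{-1/2}\D^{1/2}\big).
\end{align*}
Using H\"older's inequality in $s$, \eqref{window} and \eqref{beta3}, we obtain
\[
\int\theta|T_2|\le G^{q/2-K\eta},\qquad\Big|\int\theta T_3\Big|=\Big|\int\theta'\<v,\im\psi\>\Big|\le G^{1/4-K\eta},\qquad\int\theta|T_4|\le G^{1/2-K\eta}.
\]
Choose $\eta_0$ so that $K\eta_0<q/4$. Then all four averages are $o_B(1)$, which contradicts \eqref{lower}.
\end{proof}

\section{Eigenfunctions of the linearized operator: proof of Proposition \ref{prop:eig}}\label{sec:eig}

From now on $t=\log r$, and a dot denotes $\partial_t=r\partial_r$. We set $n=d/2$ and $\nu=n-1$, so that $p-1=2/n$, and
\[
z=-\frac{\Lambda Q}Q,\quad Y=z+1,\quad U=r^2Q^{p-1},\quad W=\frac U{n+1},\quad\Pi=\dot z-W,\quad\mu=r^{2\nu}Q^2 .
\]
Then $\dot W=-\frac2nzW$ and $\dot\mu=-2Y\mu$. Equation \eqref{gs} reads $\dot z=Y^2-\nu^2+U-r^2$. Therefore
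\begin{align}
\Pi&=Y^2-\nu^2+nW-r^2,\label{P1}\\
\dot\Pi&=2Y\Pi+2W-2r^2,\label{P2}\\
\ddot z&=2Y\dot z-(p-1)zU-2r^2 .\label{P3}
\end{align}
As $r\to0$, the functions $z+n$, $W$ and $\Pi$ are $O(r^2)$. As $r\to\infty$, $Q$ is a multiple of the Bessel function $r^{-\nu}K_\nu(r)$ up to an exponentially small relative error, and this can be differentiated. So $z/r$ and $\Pi/r$ are $1+O(r^{-1})$, and their $j$-th derivatives in $r$ are $O(r^{-1-j})$.

The quantity $\mu\Pi$ is the Pohozaev function of $Q$, and its positivity is classical.

\begin{lemma}\label{lem:Pi}
We have $\Pi>0$. Moreover $\Pi\le r$ if $d\ge3$, and $\Pi>z+\frac12$ if $d=2$.
\end{lemma}
\begin{proof}
By \eqref{P2}, $\partial_t(\mu\Pi)=2\mu r^2\big(Q^{p-1}/(n+1)-1\big)$, and the last factor is strictly decreasing. Since $\mu\Pi\to0$ as $t\to\pm\infty$, we get $\Pi>0$.

Let $d\ge3$ and $a=W/r$. The function $\mu(\Pi-r)$ tends to $0$ at $\pm\infty$, and its derivative is $2\mu r\sigma$ with $\sigma=z+\frac12+a-r$. Suppose it has a positive maximum. At that point $\Pi>r$, $\sigma=0$ and
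\[
0\ge\dot\sigma=\Pi+ra-\Big(1+\frac{2z}n\Big)a-r>a\Big(r-1-\frac{2z}n\Big).
\]
Substituting $z=r-a-\frac12$, we find $(n-2)r<\nu-2a$. Then \eqref{P1} gives
\[
\Pi-r=a\big(a-1+(n-2)r\big)+\tfrac14-\nu^2<a(\nu-1-a)+\tfrac14-\nu^2\le\tfrac14(\nu-1)_+^2+\tfrac14-\nu^2 .
\]
The right side is nonpositive because $\nu\ge\frac12$. This is a contradiction.

Let $d=2$ and $h=\Pi-z-\frac12$. By \eqref{P1} and \eqref{P2}, $\dot h=(2Y+1)h-\frac12-W$. So $\mu h/r$ is strictly decreasing. It tends to $0$ at $+\infty$, hence $h>0$.
\end{proof}

In particular $z$ increases from $-n$ to $+\infty$. Let $t_0$ be its zero.

\begin{lemma}\label{lem:W}
There is $\omega\in(0,1)$ such that $W\le n\omega^2\sech^2(\omega(t-t_0))$.
\end{lemma}
\begin{proof}
We have $\partial_t(z^2+nW)=2z\Pi$. So $z^2+nW$ has its minimum at $t_0$. It tends to $n^2$ at $-\infty$, so this minimum is $n^2\omega^2$ with $\omega\in(0,1)$. The function $h=(n\omega^2/W)^{1/2}$ satisfies $h(t_0)=1$ and $\dot h=zh/n$. Thus $h>1$ away from $t_0$, and $\dot h^2\ge\omega^2(h^2-1)$. Integrating, we get $h\ge\cosh(\omega(t-t_0))$.
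\end{proof}

Let $w=(w_1,w_2)$ be as in Proposition \ref{prop:eig}. Then $\xi=(w_1,-\im w_2)$ solves
\begin{equation}\label{xi}
L_+\xi_1=\tau\xi_2,\qquad L_-\xi_2=\tau\xi_1 .
\end{equation}
We can assume that $\tau>0$, that $\xi$ is real, and that $\xi$ is a radial function times a spherical harmonic of degree $m$. We denote the radial factor again by $\xi$, and suppose that $\xi\ne0$.

Up to exponentially decaying coefficients, $\xi_1\pm\xi_2$ solves the radial part of $(-\Delta+1\mp\tau)u=0$. So the standard asymptotic theory of ordinary differential equations \cite{CL} applies. The condition $w\in\Sigma$ excludes the unbounded and the oscillating solutions and, if $d\ge3$, the nonzero constants. We are left with the following behavior as $r\to\infty$, which can be differentiated.
\begin{itemize}
\item[(a)] If $\tau<1$, then $\xi$ decays exponentially.
\item[(b)] If $\tau=1$, then $\xi-a\,r^{2-d-m}(1,1)$ decays exponentially for some $a\in\R$.
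\item[(c)] If $\tau>1$, then $\xi=a\,r^{-(d-1)/2}e^{-\sqrt{1+\tau}\,r}\big((1,-1)+o(1)\big)$ with $a\ne0$.
\end{itemize}

For every $m$ we reduce \eqref{xi} to a system of the form
\begin{equation}\label{sys}
-\ddot F_1+V_1F_1=\tau r^2F_2,\qquad-\ddot F_2+V_2F_2=\tau r^2F_1,
\end{equation}
where both operators $-\partial_t^2+V_j$ are nonnegative. For $m\ge1$ we take $F_j=r^\nu\xi_j$ and
\[
V_1=(\nu+m)^2+r^2-pU,\qquad V_2=(\nu+m)^2+r^2-U .
\]
The nonnegativity follows from \eqref{ker}. For $m=0$ we use a Darboux transformation which removes $Q$ and $r^2Q$. It is in the spirit of the one-dimensional factorizations in \cite{CGNT,Ma}, and its first step is the passage to the phase gradient, as in \cite{Kim}.

\begin{lemma}\label{lem:darboux}
Let $m=0$. There is a nonzero solution of \eqref{sys} with the positive potentials
\[
V_1=(z-1)^2+5\Pi+\Big(3-\frac2n\Big)W,\qquad V_2=(z-1)^2+\Pi+W,
\]
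such that $F_j,\dot F_j=O(r^{n+1})$ as $r\to0$. As $r\to\infty$, in cases {\rm(a)} and {\rm(b)} we have $F_j,\dot F_j=O(r^{-\nu})$ and $\dot F_j\to0$. In case {\rm(c)}, $F_j$ and $\dot F_j$ decay exponentially and $F_1F_2<0$ for large $r$.
\end{lemma}
\begin{proof}
Let $h=r^{-2}\partial_t(\xi_2/Q)$ and $g=\dot h$. We have $L_-(Q\theta)=Qr^{-2}(-\ddot\theta+2Y\dot\theta)$ for radial $\theta$. So \eqref{xi} becomes
\[
\tau\frac{\xi_1}Q=-\dot h+2zh,\qquad\tau^2r^2\frac{\xi_2}Q=\big(-\partial_t^2+2Y\partial_t-(p-1)U\big)(-\dot h+2zh).
\]
By \eqref{P3}, the last expression is $\mathcal A_1g+4r^2h$, where
\[
\mathcal A_1=\partial_t^2-2(Y+z)\partial_t+4Yz-4\dot z+(p-1)U .
\]
Dividing by $r^2$ and differentiating, we get
\begin{equation}\label{D1}
\tau^2r^4h=(\partial_t-2)\mathcal A_1g+4r^2g .
\end{equation}
Since $V_1=(z-1)^2+5\dot z-(p-1)U$, we have
\[
\mathcal A_2:=\mu^{-1/2}(-\partial_t^2+V_1)\mu^{1/2}=-\partial_t^2+2Y\partial_t-4z+6\dot z-(p-1)U .
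\]
Thus $\mathcal A_1+\mathcal A_2=-2z\partial_t+4z^2+2\dot z$. Using \eqref{P3} again,
\begin{align*}
(\partial_t-2)\mathcal A_1+(\partial_t-2Y)\mathcal A_2&=(\partial_t-2)(\mathcal A_1+\mathcal A_2)-2z\mathcal A_2\\
&=2\ddot z-4Y\dot z+2(p-1)zU=-4r^2 .
\end{align*}
So \eqref{D1} reads $\tau^2r^4h=-(\partial_t-2Y)\mathcal A_2g$.

Let $F_1=\mu^{1/2}g$, and define $F_2$ by the first equation in \eqref{sys}. The last identity becomes
\[
(-\partial_t+z-1)F_2=\tau r^2\mu^{1/2}h .
\]
Applying $\partial_t+z-1$, which annihilates $r^2\mu^{1/2}$, we obtain the second equation in \eqref{sys}. If $F_1=0$, then $F_2$, $h$, $\xi_1$ and $\xi_2$ vanish in turn. So the solution is nonzero.

Near $r=0$, the function $r^{-n-1}F_1$ is smooth in $r^2$ and $V_1=(n+1)^2+O(r^2)$. This gives the behavior at $0$. Finally, with $\varpi=-Q'/Q=1+O(r^{-1})$,
\[
F_1=r^\nu\Big(\partial_r+\varpi-\frac1r\Big)(\partial_r+\varpi)\xi_2,\qquad\tau F_2=\Big(-\partial_r^2-\frac1r\partial_r+\frac{V_1}{r^2}\Big)F_1,
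\]
and $V_1/r^2=1+O(r^{-1})$. The behavior at infinity follows from (a)--(c). In case (c) we get $F_1\sim(\sqrt{1+\tau}-1)^2r^\nu\xi_2$ and $F_2\sim-F_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:eig}]
We reach a contradiction in each of three cases.

\smallskip\noindent\emph{The case $\tau>1$.} This case is contained in \cite{Kim}. We include a short argument, based on the sign idea of \cite{CGP}. For every $m$ we have $F_1F_2<0$ on a maximal interval $(t_*,\infty)$. If $t_*$ is finite, choose $j$ with $F_j(t_*)=0$. Otherwise take $j=1$. Then
\[
0\le\int_{t_*}^\infty(\dot F_j^2+V_jF_j^2)=\tau\int_{t_*}^\infty r^2F_1F_2<0 .
\]

\smallskip\noindent\emph{The case $\tau\le1$, $m\ge1$.} By (a) and (b), $F=(F_1,F_2)$ lies in the kernel of the quadratic form
\[
\mathcal Q(F)=\sum_{j=1,2}\int\big(\dot F_j^2+(V_j-r^2)F_j^2\big)+\int r^2(F_1^2+F_2^2-2\tau F_1F_2).
\]
The last integrand is nonnegative. For $k\ge1$ we have the P\"oschl--Teller inequality
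\[
\int\big(\dot h^2-k(k+1)\omega^2\sech^2(\omega(t-t_0))h^2\big)\ge-k^2\omega^2\int h^2 .
\]
If $h(t_0)=0$, the factor $k^2$ on the right can be replaced by $(k-1)^2$. Indeed, $\sech^k$ and $\tanh\,\sech^{k-1}$ are the corresponding positive solutions on the line and on a half-line. By Lemma \ref{lem:W}, $U$ and $pU$ are bounded by these potentials with $k=n$ and $k=n+1$, respectively. Since $\omega<1$, the form $\mathcal Q$ is positive definite for $m\ge2$, which is a contradiction. For $m=1$ it is positive definite on the hyperplane $F_1(t_0)=0$.

Let $m=1$ and $F^0=r^\nu(-Q',\delta rQ)$. Since $L_+\partial_jQ=0$ and $Q'<0$, we have $\mathcal Q(F^0)<0$ for small $\delta>0$. Then $\mathcal Q\le0$ on the two-dimensional span of $F$ and $F^0$. This span meets the hyperplane nontrivially, which is again a contradiction.

\smallskip\noindent\emph{The case $\tau\le1$, $m=0$.} We claim that there is a bounded, piecewise smooth and continuous function $\varphi$, with $\varphi=0$ if $d=2$, such that
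\[
\mathbf B=\begin{pmatrix}V_1+\dot\varphi-\varphi^2&-r^2\\-r^2&V_2+\dot\varphi-\varphi^2\end{pmatrix}
\]
is positive definite almost everywhere. It then remains so if the off-diagonal entries are multiplied by $\tau$. The function $\mathcal K=\sum_j(F_j\dot F_j+\varphi F_j^2)$ tends to $0$ at $\pm\infty$ by Lemma \ref{lem:darboux}, and
\[
\dot{\mathcal K}=\sum_j(\dot F_j+\varphi F_j)^2+\sum_j(V_j+\dot\varphi-\varphi^2)F_j^2-2\tau r^2F_1F_2 .
\]
Hence $F=0$, which is the desired contradiction. It remains to prove the claim.

Let $d\ge3$. Take $\varphi=z-1-k\Pi$ with $k=\max\{\frac12,1-\frac1r\}$. This function is bounded, since $z$ and $\Pi$ are $r+O(1)$. By \eqref{P2},
\[
V_2+\dot\varphi-\varphi^2=2(1-k)W+\sigma(\Pi),\qquad\sigma(x):=2kr^2+(2-4k-\dot k)x-k^2x^2 .
\]
Also $V_1\ge V_2+4\Pi$. Since $(1-k)W>0$, it is enough to show that the matrix
\[
\begin{pmatrix}\sigma(x)+4x&-r^2\\-r^2&\sigma(x)\end{pmatrix}
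\]
is nonnegative at $x=\Pi$. This matrix is a concave function of $x$, and $0<\Pi\le r$ by Lemma \ref{lem:Pi}. So we only need to check $x=0$ and $x=r$.
\begin{itemize}
\item At $x=0$ we have $\sigma=2kr^2\ge r^2$.
\item At $x=r<2$ we have $\sigma=\frac34r^2$ and $\sigma(\sigma+4r)=\frac9{16}r^4+3r^3\ge r^4$.
\item At $x=r>2$ we have $\sigma=r^2-2r+2$ and $\sigma(\sigma+4r)=r^4+4$.
\end{itemize}

Let $d=2$ and $\varphi=0$. We have
\[
\big((z-1)^2+5\Pi\big)\big((z-1)^2+\Pi\big)-(Y^2-\Pi)^2=4\Pi^2+8\Pi(z^2-z+1)-8z(z^2+1).
\]
The right side is positive if $z\le0$. If $z>0$, it increases with $\Pi>0$ and equals $5$ at $\Pi=z+\frac12$, so it is positive by Lemma \ref{lem:Pi}. The Cauchy--Schwarz inequality and \eqref{P1} now give $\sqrt{V_1V_2}>W+Y^2-\Pi=r^2$. This proves the claim.
\end{proof}

\section{The Spectral Property in large dimension: proof of Theorem \ref{thm:false}}

Let $\eps=\im r^{-\nu}F(t)\mathcal Y(y/r)$, where $F\in C_c^\infty(\R)$ is real and $\mathcal Y$ is a normalized real spherical harmonic of degree $2$. Then $\eps$ satisfies all the orthogonality conditions of the Spectral Property. Since $y\cdot\nabla Q=-(z+n)Q$, formula \eqref{form} gives
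\[
\mathcal H(\eps)=\int\Big(\dot F^2+\Big[(n+1)^2-\Big(1+\frac zn\Big)U\Big]F^2\Big)dt .
\]
Let $I$ be the interval on which $n/4\le z\le n/2$, and let $d\ge4$. By \eqref{P1} and Lemmas \ref{lem:Pi} and \ref{lem:W}, on $I$ we have $r^2\le Y^2+n^2\le4n^2$. Hence $\dot z=W+\Pi\le3n$ there, and $|I|\ge1/12$.

Again by \eqref{P1}, $U\ge\nu^2-Y^2$. Since $(1+x)(1-x^2)\ge9/8$ on $[\frac14,\frac12]$, the expression in square brackets is at most $-n^2/8+O(n)$ on $I$, with an absolute implied constant. Take for $F$ a translate, supported in $I$, of a fixed nonzero function whose support has length $1/12$. Then $\mathcal H(\eps)<0$ for all large $n$. \qed

\end{document}
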